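\documentclass[amsmath,amssymb]{revtex4}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\one}{\mathbf 1}
\newcommand{\cI}{\mathcal I}
\begin{document}

\title{Generalized Fokker-Planck equation from Hamiltonian dynamics:\\
error bound, dressed momentum, and recollisions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A particle of mass $M$ is coupled by a soft repulsive potential to a one-dimensional ideal gas of molecules of mass $m\ll M$. A Fokker-Planck equation of order $(m/M)^2$ is derived from Newton's equations, at arbitrary density and with all recollisions included. Its error is proved to be $O((m/M)^2)$, uniformly in time after one collision time. The equation is van Kampen's with a renormalized friction coefficient, and its stationary solution is Maxwellian. The non-Maxwellian equation of Plyukhin is shown to hold, with the same accuracy, for a different variable: the momentum plus the impulse still to be delivered by unfinished collisions. The error bound is sharp, and no time-local equation exists at the next order. There recollisions add to the momentum autocorrelation function an explicit negative term with a power-law tail.
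\end{abstract}

\maketitle

\section{Introduction}

This paper asks how far the Fokker-Planck equation (FPE) for a heavy particle can be expanded in the mass ratio $\lambda^2=m/M$, and how accurate the expansion is. We use units $m=k_BT=1$ and the scaled momentum $p=\lambda P$, and write $\partial=\partial/\partial p$. For a one-dimensional gas with $\nu$ molecules per unit length and instantaneous, independent collisions, van Kampen~\cite{VK} obtained
\begin{equation}
\partial_t f=\{\lambda^2D_2+\lambda^4D_4\}f,\label{VKE}
\end{equation}
where $\gamma=8\nu/\sqrt{2\pi}$ and
\begin{equation}
D_2=\gamma\{\partial p+\partial^2\},\qquad
D_4=\gamma\left\{-\partial p+\tfrac16\partial p^3-2\partial^2+\tfrac32\partial^2p^2
+\tfrac83\partial^3p+\tfrac43\partial^4\right\}.
\end{equation}

In a mechanical gas collisions overlap in time, and a molecule may hit the particle more than once. Plyukhin~\cite{P08,P06} treated the finite collision time by a formal expansion of the Langevin equation. He found an additional term,
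\begin{equation}
\partial_t f=\{\lambda^2D_2+\lambda^4D_4+\lambda^4D_2^\star\}f,\qquad
D_2^\star=\gamma\kappa\{\partial p+2\partial^2\},\qquad
\kappa=\int_0^\infty t\,C_0(t)\,dt,\label{PE}
\end{equation}
where $C_0$ is the autocorrelation function of the force on a fixed particle. This equation predicts the stationary value $\av{p^2}=1+\lambda^2\kappa$ instead of $1$. The meaning of that prediction was left open.

Other formal schemes do give a Maxwellian equilibrium. They include the projection of the Liouville equation by van Kampen and Oppenheim~\cite{VKO} and Plyukhin's later moment equations~\cite{P11}. They do not control the remainder, and Ref.~\cite{P11} names the boundedness of the expansion at all times as an unproved assumption. Rigorous work, starting with Holley~\cite{Holley}, has established Ornstein-Uhlenbeck, Brownian and Landau limits in several models~\cite{DGL,ST,KL,BGS,BL}. These are leading-order results. Recollisions can be suppressed by removing slow molecules from the gas~\cite{Chernov}, but the bath is then not thermal. To our knowledge, the terms of order $\lambda^4$ have not been justified for a Maxwellian gas.

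We obtain three results for the generalized Rayleigh model of Refs.~\cite{P08,PS}, with the parabolic potential replaced by a class of convex ones. First, the momentum obeys
\begin{equation}
\partial_t f=\{\lambda^2(1+\lambda^2\kappa)D_2+\lambda^4D_4\}f.\label{main}
\end{equation}
The terms of order $\lambda^4$ act over times $\lambda^{-2}$ and change averages by $O(\lambda^2)$. We prove that the error in averages is $O(\lambda^4)$, uniformly in time. Second, Eq.~(\ref{PE}) holds with the same accuracy for a dressed momentum, whose equilibrium distribution is not the Maxwellian. Third, the expansion ends here: no operator $\lambda^6D_6$ added to Eq.~(\ref{main}) improves the order of the error. We compute the recollision term responsible for this.

Recollisions are known to produce algebraic relaxation in other settings, such as the equal-mass gas~\cite{Jepsen,BBV} and a body in a continuous free gas~\cite{CMP}. Our method combines perturbed test functions~\cite{PSV} with a forward-backward decomposition in the spirit of Ref.~\cite{LZ}. The main step is an exact identity in which the effect of recollisions is bounded by a product of two small factors, one for each direction of time.

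Section II defines the model and Section III derives this identity. Section IV introduces the dressed momentum. The first two results are stated precisely and proved in Section V, and the third in Section VI. Section VII discusses their scope. Estimates for slow molecules are proved in the Appendix.

\section{Generalized Rayleigh model}

The particle is impenetrable and has two soft faces. A molecule has a label $\sigma=+1$ on the left and $\sigma=-1$ on the right. Let $y$ be its depth of penetration into the corresponding face, negative outside. Let $v$ be its laboratory velocity toward the particle, and $w=v-\sigma\lambda p$ its relative velocity. The equations of motion are
\begin{equation}
\dot p=\lambda F,\qquad F=\sum_i\sigma_iU'(y_i),\qquad
\dot y_i=w_i,\qquad \dot v_i=-U'(y_i).\label{eom}
\end{equation}
The potential vanishes for $y\le0$ and is $C^2$ on $[0,\infty)$, with
\begin{equation}
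U(0)=U'(0)=0,\qquad 0<k_-\le U''(y)\le k_+ .
\end{equation}
The case $U=\omega^2y^2/2$ is the model of Refs.~\cite{P08,PS}. We denote by $\Phi_t$ the flow of $(y,w)$ when the particle is held fixed. It is Lipschitz, and by Sturm comparison its collisions last at most $t_c=\pi/\sqrt{k_-}$.

Let $g$ be the standard Gaussian density. In equilibrium $p$ has density $g$, and the points $(\sigma_i,y_i,v_i)$ form an independent Poisson process of intensity $\nu e^{-U(y)}g(v)$. The infinite dynamics exists and preserves this state. Indeed, on a ring of length $L$ the system is finite and the Gibbs state is invariant. This bounds $\int_{-t}^t|p|\,ds$ in probability, uniformly in $L$. Distant molecules therefore do not reach the particle, and the motion stabilizes as $L\to\infty$.

Brackets $\av{\cdot}$ and norms $\|\cdot\|_q$ refer to equilibrium. If the particle is released into the equilibrated bath with momentum density $f_0=hg$, the mean of $\phi(p)$ at time $t$ is $\av{h(p_0)\phi(p_t)}$. We assume that $h$ and $\phi$ are smooth and that they and all their derivatives grow at most polynomially. Constants $C,c,k$ may depend on $U,\nu,h,\phi$, but not on time or on $\lambda$, which is taken small.

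Two one-molecule functions will be used throughout,
\begin{equation}
r=\sqrt{w^2+2U(y)},\qquad \Psi=w+r .
\end{equation}
For a fixed particle $r$ is the exit speed, so $\Psi\in[0,2r]$ is the impulse that the molecule has yet to deliver. It equals $2w$ on entry and $0$ on exit. Under the full dynamics,
\begin{equation}
\dot r=-\sigma\lambda^2F\,w/r,\qquad \dot\Psi=-U'-\sigma\lambda^2F\,\Psi/r.\label{psidot}
\end{equation}

The local state $Z$ consists of $p$ and the triples $(\sigma_i,y_i,w_i)$ with $y_i>0$. Unless stated otherwise, sums over $i$ run over these molecules. The size of $Z$ is measured by $Q=1+|p|+\sum_i(1+r_i)$, whose moments are all bounded.

Each entry of a molecule into the zone $y>0$ defines a point $(s,\sigma,w)$, where $s$ is the time and $w>0$. Define the signed measure
\begin{equation}
d\mu=\sum_{\rm entries}\delta_{(s,\sigma,w)}-\nu\,w\,g(w+\sigma\lambda p_s)\,dw\,ds.\label{mu}
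\end{equation}
Integrals over $\mu$ include the sum over $\sigma$, and $|d\mu|$ denotes the sum of the two parts.

A stationary flow crosses the surface $y_i=0$ at a rate equal to the invariant density times the normal velocity $w$. Also, a Poisson gas conditioned to have a molecule at a given point is the same gas with that molecule inserted (Mecke's formula~\cite{LP}). Consequently, for an integrable functional $H(s,\sigma,w)$ of the trajectory,
\begin{equation}
\Bigl\langle\int H\,d\mu\Bigr\rangle=0
\quad\text{if $H(s,\sigma,w)$ is unchanged by inserting a molecule $(\sigma,0,w)$ at time $s$.}\label{flux}
\end{equation}
The trajectory with the inserted molecule is obtained by solving Eqs.~(\ref{eom}) from time $s$ in both directions. No independence of collisions is assumed in (\ref{flux}).

For a function $B(Z)$, let $\Delta B$ be its jump when a molecule $(\sigma,w)$ enters. We consider locally Lipschitz functions that do not jump at exits and satisfy $|\Delta B|\le Cw(Q+w)^k$. They and their derivatives are polynomially bounded in $Q$ at fixed $\lambda$. The chain rule gives the exact equation
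\begin{equation}
dB(Z_s)=GB\,ds+\int_{\sigma,w}\Delta B\,d\mu,\label{chain}
\end{equation}
\begin{equation}
GB=\sum_i\bigl\{w_i\partial_{y_i}-(U'(y_i)+\sigma_i\lambda^2F)\partial_{w_i}\bigr\}B
+\lambda F\partial_pB+\nu\sum_\sigma\int_0^\infty\! dw\,w\,g(w+\sigma\lambda p)\,\Delta B.\label{G}
\end{equation}
Lipschitz regularity suffices, because the stationary process spends no time in a null set. Over bounded times, all integrals below have finite moments of every order (see the Appendix).

\section{Exact equation for correlation functions}

Take a time-dependent function $u_t(Z)$ of this kind, with residual $E_t=(G-\partial_t)u_t$. By Eq.~(\ref{chain}),
\begin{equation}
u_0(Z_t)=u_t(Z_0)+\int_0^tdY_s,\qquad
dY_s=E_{t-s}(Z_s)\,ds+\int_{\sigma,w}\Delta u_{t-s}(Z_s)\,d\mu.\label{forw}
\end{equation}

Time reversal $\vartheta$ changes the signs of $p$ and of all $w_i$. It preserves equilibrium and exchanges entries with exits. It turns $\mu$ into a measure $\tilde\mu$ that counts exits with speed $w$, minus $\nu wg(w-\sigma\lambda p)\,dw\,ds$. Take a second function $\check u_s$ with residual $\check E_s$, and put $\tilde u_s=\check u_s\circ\vartheta$. Applied to the reversed trajectory, Eq.~(\ref{forw}) reads
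\begin{equation}
\tilde u_0(Z_0)=\tilde u_s(Z_s)+\int_0^sd\tilde Y_{s'},\qquad
d\tilde Y_{s'}=\check E_{s'}(\vartheta Z_{s'})\,ds'+\int_{\sigma,w}\Delta\check u_{s'}(\vartheta Z_{s'})\,d\tilde\mu.\label{back}
\end{equation}

Multiply (\ref{forw}) by $\tilde u_0(Z_0)$, substitute (\ref{back}) under the integral, and average. The term $\tilde u_s\,\Delta u_{t-s}\,d\mu$ has zero mean by (\ref{flux}), since $Z_s$ does not include the entering molecule. We obtain
\begin{equation}
\av{\tilde u_0(Z_0)\,u_0(Z_t)}=\av{\tilde u_0u_t}+\int_0^t\av{\tilde u_sE_{t-s}}\,ds+\mathcal C,\qquad
\mathcal C=\Bigl\langle\iint_{0<s'<s<t}d\tilde Y_{s'}\,dY_s\Bigr\rangle.\label{exact}
\end{equation}
The first two terms are static averages. We now show that most of $\mathcal C$ vanishes.

Given a point $(s,\sigma,w)$, follow backward the straight path of a molecule arriving at the face with these data. Let $s_-<s$ be the last time at which this path meets the face, or $-\infty$ if it never does. Call the point \emph{returning} if $s_->-\infty$. For an exit point at time $s'$, define $s'_+>s'$ and the word returning in the same way, forward in time. For the residual parts of $dY$ and $d\tilde Y$, set $s_-=s$ and $s'_+=s'$.

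A molecule inserted at time $s$ exerts no force during $(s_-,s)$. It therefore changes neither $s_-$ nor the local state on that open interval. By (\ref{flux}), the region $s'>s_-$ contributes nothing to $\mathcal C$.

In the remaining region $s'\le s_-$, consider the part with $s<s'_+$ and integrate over $s$ first. The condition $s'\le s_-$ depends only on the particle's path in $[s',s]$. The inner integral thus depends only on the local state in $(s',s'_+)$, and inserting an outgoing molecule at $s'$ does not change it. This part vanishes by the time reverse of (\ref{flux}).

What is left involves only returning points of $\mu$ and $\tilde\mu$. The Cauchy-Schwarz inequality gives
\begin{equation}
|\mathcal C|\le\|\tilde{\mathcal V}\|_2\,\|\mathcal V\|_2,\qquad
\mathcal V=\int_0^t|E_{t-s}|\,ds+\int_0^t\one_{\rm ret}\,|\Delta u_{t-s}|\,|d\mu|,\label{product}
\end{equation}
with $\tilde{\mathcal V}$ defined likewise. The same proof works when the four integrands are replaced by any other functions of $(s,\sigma,w,Z_s)$.

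To estimate $\mathcal V$, let $I=[s_0,s_0+\lambda^{-2}]$ and
$\Sigma_I(\rho)=\int_I\one[w\le\lambda\rho]\,w\,|d\mu|$. The Appendix proves that
\begin{gather}
\|\sup_IQ\|_q\le C_{q,\epsilon}\lambda^{-\epsilon},\qquad \|\sup_I|p|\|_q\le C_q
\qquad(q<\infty,\ \epsilon>0),\label{sups}\\
\|\Sigma_I(\rho)\|_q\le C_q\lambda\qquad(q<3).\label{slow}
\end{gather}
Here $\rho$ is any random variable whose moments are bounded uniformly in $\lambda$.

At a returning point, $\sigma v$ equals the particle's mean velocity over $[s_-,s]$. For $s\in I$ this implies
\begin{equation}
w\le\lambda\rho_I,\qquad \rho_I=2\sup_I|p|+\sup_{x>0}\frac1x\int_{s_0-x}^{s_0}|p|\,ds.\label{rho}
\end{equation}
The maximal ergodic theorem bounds the $L^q$ norm of the last term by $\frac q{q-1}\|p\|_q$. Thus $\rho_I$ has bounded moments, however long ago the previous collision occurred. H\"older's inequality now yields
\begin{equation}
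\Bigl\|\int_I\one_{\rm ret}|H|\,|d\mu|\Bigr\|_{5/2}\le C\lambda^2
\qquad\text{if}\quad |H|\le\lambda w\bigl\{(1+|p|)^k+\lambda^{1/2}(Q+w)^k\bigr\}.\label{ret}
\end{equation}
It remains to construct a function $u_t$ with a small residual.

\section{Dressed momentum}

Define
\begin{equation}
\Pi=p+\lambda S,\qquad S=\sum_i\sigma_i\Psi_i.\label{Pi}
\end{equation}
This variable jumps by $2\lambda\sigma w$ at an entry and is continuous at an exit. By (\ref{psidot}), between these events $\dot\Pi=-\lambda^3Fn$, where $n=\sum_i\Psi_i/r_i$. Hence
\begin{equation}
G\psi(\Pi)=-\lambda^3Fn\,\psi'(\Pi)+\nu\sum_\sigma\int_0^\infty\!dw\,w\,g(w+\sigma\lambda p)
\{\psi(\Pi+2\lambda\sigma w)-\psi(\Pi)\}.
\end{equation}
Expand the integral at fixed $p$ and $\Pi$. Odd powers of $\lambda$ cancel in the sum over $\sigma$. Since $\int_0^\infty w^3g\,dw=2g(0)$ and $\int_0^\infty w^5g\,dw=8g(0)$, the integral term is
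\[
\lambda^2\gamma(\psi''-p\psi')+\lambda^4\gamma\left(-\tfrac16p^3\psi'+\tfrac32p^2\psi''-\tfrac83p\psi'''+\tfrac43\psi''''\right)+O(\lambda^6).
\]
Let $A_2,A_4$ be the adjoints of $D_2,D_4$, and let $A^\star=2\partial^2-p\partial$. Substituting $p=\Pi-\lambda S$ gives
\begin{equation}
G\psi(\Pi)=\bigl(\{\lambda^2A_2+\lambda^4(A_4+\gamma A^\star)\}\psi\bigr)(\Pi)
+\lambda^3(\gamma S-Fn)\psi'(\Pi)+O(\lambda^5).\label{Gpsi}
\end{equation}
Similarly, if $B$ depends only on the molecular variables $(\sigma_i,y_i,w_i)$, then $g'=-wg$ gives
\begin{equation}
G\{B\psi(\Pi)\}=(G_0B)\psi+\lambda(JB)(2\psi'-\Pi\psi)+O(\lambda^2),\qquad
JB=\nu\sum_\sigma\sigma\int_0^\infty\!dw\,w^2g(w)\,\Delta B.\label{GB}
\end{equation}
Here $G_0$ is $G$ at $\lambda=0$. The remainders are bounded in the next section.

The operator $G_0$ generates the motion $\Phi_t$ with a Poisson inflow of molecules. The zone is completely renewed in time $t_c$, so $e^{t_cG_0}B=\av B_0$, the equilibrium average for a fixed particle. Cumulants of one-body sums in this state are one-body integrals. For functions independent of $\sigma$ we write
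\begin{equation}
\cI[\alpha]=2\nu\int_0^\infty\!dy\int\!dw\,e^{-U}g(w)\,\alpha
=2\nu\int_0^\infty\!dw\,w\,g(w)\int_{\rm collision}\!dt\,\alpha(\Phi_t(0,w)).\label{I}
\end{equation}
The second form follows from Liouville's theorem. The impulse already delivered by a molecule is $r-w$. Therefore
\begin{equation}
\kappa=\int_0^\infty\!\!\int_0^\infty\! C_0(s+s')\,ds\,ds'=\cI[(r-w)(r+w)]=4\nu\int_0^\infty Ue^{-U}dy,\label{kappa}
\end{equation}
which is twice the mean interaction energy. With $\bar n=\cI[1]$ we also have
\begin{equation}
\cI[w^2]=\bar n,\qquad \cI[r^2]=\bar n+\kappa,\qquad \cI[rU']=\gamma,\label{ints}
\end{equation}
and $\cI$ vanishes on functions odd in $w$.

We now remove the fluctuating terms from (\ref{Gpsi}). Because $\Psi/r$ is not Lipschitz at grazing collisions, we replace $n$ by
\[
n_\delta=\sum_i\frac{\Psi_i}{\max(r_i,\delta)},\qquad\delta=\lambda^{3/2}.
\]
Define two correctors,
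\begin{equation}
\Theta=-\int_0^{t_c}e^{sG_0}(Fn_\delta-\gamma S)\,ds,\qquad
\Xi=\int_0^{t_c}e^{sG_0}(J\Theta-\av{J\Theta}_0)\,ds.
\end{equation}
Call a function odd or even according to its behavior when all $\sigma_i$ change sign, with $p,y_i,w_i$ fixed. The function $Fn_\delta-\gamma S$ is odd and so has zero mean. It follows that $\Theta$ is odd, $\Xi$ is even, and
\begin{equation}
G_0\Theta=Fn_\delta-\gamma S,\qquad G_0\Xi=\av{J\Theta}_0-J\Theta.\label{cell}
\end{equation}

The constant $\av{J\Theta}_0$ can be found without evaluating $\Theta$. Since $\Phi_t$ conserves $r$, multiplying the inflow by $e^{\eta\sigma w}$ multiplies the stationary Poisson intensity by $e^{\eta\sigma r}$. Differentiating the stationarity condition at $\eta=0$ gives
\[
\av{JB}_0=-\av{R\,G_0B}_0,\qquad R=\sum_i\sigma_ir_i .
\]
By (\ref{ints}), $\av{RS}_0=\bar n+\kappa$ and
$\av{RFn}_0=\cI[rU']\,\cI[\Psi/r]+\cI[U'\Psi]=\gamma\bar n+\gamma$.
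The region $r<\delta$ of the zone has area $O(\delta^2)$. Hence
\begin{equation}
\av{J\Theta}_0=\gamma(\kappa-1)+O(\delta^2).\label{JT}
\end{equation}
Adding $\av{J\Theta}_0A^\star$ to the fourth-order operator in (\ref{Gpsi}) produces
\begin{equation}
\hat A_4=A_4+\gamma\kappa A^\star,
\end{equation}
which is the adjoint of $D_4+D_2^\star$.

We also need bounds on the correctors. Each is a time integral of a polynomial of degree at most two, with bounded coefficients, in sums $\sum_i\alpha\circ\Phi_s$. Here $\alpha$ is $\sigma U'$, $\sigma\Psi$ or $\Psi/\max(r,\delta)$, and the last occurs at most once in a monomial. All three vanish on and after exit. The first two are $O(r)$ with bounded gradient. The third is at most $2\min(1,r/\delta)$, with gradient $O(1/\max(r,\delta))$. For $B=\Theta$ or $\Xi$ we therefore have, uniformly in $\delta$,
\begin{equation}
|B|\le CQ^2,\qquad |\Delta B|\le CQ\{w+\min(1,w/\delta)\},\qquad
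\sum_i|\partial_{w_i}B|\le CQ^2\,\Gamma,\label{corr}
\end{equation}
where $\Gamma=1+\sum_i1/\max(r_i,\delta)$. The Poisson moment formulas and the area estimate above give
\begin{equation}
\|Q^k\Gamma\|_1\le C,\quad \|Q^k\Gamma\|_2\le C|\ln\delta|^{1/2},\quad
\|Q^k(n-n_\delta)\|_1\le C\delta^2,\quad \|Q^k(n-n_\delta)\|_2\le C\delta.\label{norms}
\end{equation}

\section{Generalized Fokker-Planck equation}

The coefficient of $\partial^4$ in $D_4$ is positive, so the fourth-order equations must be solved order by order. Put $\tau=\lambda^2t$. By the solution of $\partial_tf=\{\lambda^2D_2+\lambda^4D'\}f$ with initial value $f_0+\lambda^2f_1$ we mean
\begin{equation}
f=e^{\tau D_2}(f_0+\lambda^2f_1)+\lambda^2\int_0^\tau e^{(\tau-x)D_2}D'e^{xD_2}f_0\,dx.\label{sol}
\end{equation}

\medskip\noindent
{\bf Theorem 1.} \emph{Let $\nu>0$ be arbitrary and $f_0=hg$.}

\emph{(a) Let $f$ solve Eq.~(\ref{main}) with $f_1=-(\kappa/\gamma)D_2f_0$. Then}
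\begin{equation}
\sup_{t\ge t_c}\Bigl|\av{h(p_0)\phi(p_t)}-\int\phi f\,dp\Bigr|\le C\lambda^4.\label{thm1}
\end{equation}

\emph{(b) Let $f$ solve Eq.~(\ref{PE}) with $f_1=\{(\bar n/\gamma)D_2+\frac12\kappa\partial^2\}f_0$. Then the same bound holds for $\av{h(p_0)\phi(\Pi(Z_t))}$, for all $t\ge0$.}
\medskip

To this accuracy, the initial correction in (a) amounts to starting Eq.~(\ref{main}) from $f_0$ at time $\kappa/\gamma$.

To prove (a) we need a function that starts from $\phi(p)$, so the dressing is switched on gradually. Put
\[
\Psi_t=\Psi-\Psi\circ\Phi_t,\qquad \Pi_t=p+\lambda\sum_i\sigma_i\Psi_t(y_i,w_i).
\]
Then $\Pi_0=p$, and $\Pi_t=\Pi$ for $t\ge t_c$. The force again cancels, because $(w\partial_y-U'\partial_w-\partial_t)\Psi_t=-U'$. Expanding as before, we find
\begin{equation}
(G-\partial_t)\psi(\Pi_t)=\lambda^2(A(t)\psi)(\Pi_t)+O(\lambda^3),\qquad A(t)=a(t)\partial^2-b(t)\,p\partial,\label{layer}
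\end{equation}
\[
a(t)=\nu\int_0^\infty wg\,\Psi_t(0,w)^2\,dw,\qquad b(t)=2\nu\int_0^\infty w^2g\,\Psi_t(0,w)\,dw .
\]
For $t\ge t_c$ we have $A(t)=A_2$. By (\ref{I}) and (\ref{ints}),
\[
\int_0^\infty(\gamma-a)\,dt=\tfrac12\cI[4r^2-(r-w)^2]=\bar n+\tfrac32\kappa,\qquad
\int_0^\infty(\gamma-b)\,dt=\cI[r(r+w)]=\bar n+\kappa .
\]
In operator form,
\begin{equation}
\int_0^\infty(A_2-A(t))\,dt=W+\frac\kappa\gamma A_2,\qquad W=\frac{\bar n}\gamma A_2+\frac\kappa2\partial^2.
\end{equation}

Choose a smooth $\theta(t)$ with $\theta(0)=0$ and $\theta=1$ for $t\ge t_c$. Define
\begin{eqnarray}
\phi_t&=&e^{\tau A_2}\Bigl\{1-\lambda^2\Bigl(W+\frac\kappa\gamma A_2\Bigr)\Bigr\}\phi
+\lambda^2\!\int_0^\tau\! e^{(\tau-x)A_2}\hat A_4e^{xA_2}\phi\,dx
+\lambda^2\!\int_t^\infty\!(A_2-A(s))\phi\,ds,\label{phit}\\
u_t&=&\phi_t(\Pi_t)+\theta(t)\bigl\{\lambda^3\Theta\,\phi_t'(\Pi)+\lambda^4\Xi\,(A^\star\phi_t)(\Pi)\bigr\}.\label{ut}
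\end{eqnarray}
Then $u_0=\phi(p)$. Construct $\check u_t$ in the same way from $h(-p)$, so that $\tilde u_0=h(p)$. We estimate the residual and then the three terms of Eq.~(\ref{exact}).

\emph{The residual.} The Ornstein-Uhlenbeck semigroup satisfies $\partial e^{\tau A_2}=e^{-\gamma\tau}e^{\tau A_2}\partial$ and preserves polynomial bounds. The operator $\hat A_4$ annihilates constants. Every $p$-derivative of $\phi_t$ is therefore bounded by $e^{-\gamma\tau/2}$ times a polynomial.

For $t\ge t_c$ we have $\partial_t\phi_t=(\lambda^2A_2+\lambda^4\hat A_4)\phi_t+O(\lambda^6)$. Apply (\ref{Gpsi}) to the first term of $u_t$ and (\ref{GB}) to the other two. By (\ref{cell}) and (\ref{JT}), all terms through order $\lambda^4$ cancel, apart from the cutoff error:
\begin{equation}
E_t=\lambda^3F(n_\delta-n)\phi_t'(\Pi)+\lambda^5E^{\rm odd}+\lambda^6E'\qquad(t\ge t_c).\label{E1}
\end{equation}
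For $t<t_c$ we have $\partial_t\phi_t=\lambda^2A(t)\phi_t+O(\lambda^4)$, and (\ref{layer}) gives
\begin{equation}
E_t=\lambda^3E^{\rm odd}+\lambda^4E'\qquad(t<t_c).\label{E2}
\end{equation}
In both cases $E^{\rm odd}$ is the next Taylor coefficient, and Taylor's theorem with (\ref{corr}) gives
\[
|E^{\rm odd}|+|E'|\le Ce^{-\gamma\tau/2}Q^k\Gamma .
\]
The factor $\Gamma$ comes from the term $\lambda^2F\sum_i\sigma_i\partial_{w_i}$ of $G$ acting on the correctors. At fixed $t,\tau,\delta$, both $G$ and $u_t$ are invariant under $(\lambda,\sigma_i)\to(-\lambda,-\sigma_i)$. Hence $E^{\rm odd}$ is indeed odd.

\emph{The term $\mathcal C$.} Equations (\ref{norms}), (\ref{E1}) and (\ref{E2}) give
\begin{equation}
\int_0^\infty\|E_t\|_2\,dt\le C\bigl\{\lambda^3+\lambda^{-2}(\lambda^3\delta+\lambda^5|\ln\delta|^{1/2})\bigr\}\le C\lambda^{5/2}.\label{Eint}
\end{equation}
Since $\lambda^3/\delta=\lambda^{3/2}$, the bounds (\ref{corr}) also give
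\[
|\Delta u_t|\le Ce^{-\gamma\tau/2}\lambda w\{(1+|p|)^k+\lambda^{1/2}(Q+w)^k\}.
\]
Cover $[0,t]$ by intervals of length $\lambda^{-2}$, apply (\ref{ret}) to each, and sum the geometric series. We get $\|\mathcal V\|_2,\|\tilde{\mathcal V}\|_2\le C\lambda^2$. By (\ref{product}), $|\mathcal C|\le C\lambda^4$ for all $t$.

\emph{The second term.} Given $p$, the zone has Poisson intensity $\nu e^{-U}g(w+\sigma\lambda p)$. This law is symmetric in $\sigma$ at $\lambda=0$, and its logarithmic derivative in $\lambda$ is bounded by $CQ^3$. Averaging an odd function therefore gains a factor $\lambda$. Moreover, $\tilde u_s$ is a polynomially bounded function of $p$ plus $O(\lambda Q^k)$, uniformly in $s$. The $L^1$ bounds in (\ref{norms}), with $\lambda^3\delta^2=\lambda^6$, now give
\[
|\av{\tilde u_sE_t}|\le C\lambda^4\quad(t<t_c),\qquad
|\av{\tilde u_sE_t}|\le C\lambda^6e^{-\gamma\tau/2}\quad(t\ge t_c).
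\]
The second term in (\ref{exact}) is thus $O(\lambda^4)$ for all $t$.

\emph{The first term.} At fixed $p$ the mean of $S$ is $-\lambda p\,\cI[w\Psi]+O(\lambda^3)$, where $\cI[w\Psi]=\bar n$. The mean of $S^2$ is $\cI[\Psi^2]+O(\lambda^2)$, where $\cI[\Psi^2]=2\bar n+\kappa$. The means of $S^3$ and $\Theta$ are $O(\lambda)$. For $t\ge t_c$ it follows that
\begin{equation}
\av{h\,u_t}=\int f_0\,(1+\lambda^2W)\phi_t\,dp+O(\lambda^4).\label{static}
\end{equation}
The commutator $[W,A_2]$ equals $-\gamma\kappa\partial^2$, so
\[
We^{\tau A_2}-e^{\tau A_2}W=-\gamma\kappa\int_0^\tau e^{(\tau-x)A_2}\partial^2e^{xA_2}dx.
\]
On inserting (\ref{phit}) into (\ref{static}), the two terms containing $W$ therefore replace $\hat A_4$ by
\begin{equation}
\hat A_4-\gamma\kappa\partial^2=A_4+\kappa A_2.\label{undress}
\end{equation}
This is the adjoint of the fourth-order operator in Eq.~(\ref{main}). The remaining factor $1-\lambda^2\kappa A_2/\gamma$ gives the stated $f_1$. Part (a) is proved.

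For (b), replace $\Pi_t$ by $\Pi$ in (\ref{ut}). In (\ref{phit}), omit the last term and the $\lambda^2$ term in braces. Then $u_0=\phi(\Pi)$. The function $\check u_t$ and all the estimates are unchanged, and (\ref{static}) now holds for every $t\ge0$. It is the adjoint form of (\ref{sol}) with $D'=D_4+D_2^\star$ and the stated $f_1$. This completes the proof.

\section{Recollisions and the next order}

The next correction is expressed through an auxiliary problem. Let $\hat p(\tau)$ be the stationary Ornstein-Uhlenbeck process
\[
d\hat p=-\gamma\hat p\,d\tau+\sqrt{2\gamma}\,d\mathcal B,
\]
where $\mathcal B$ is a standard Brownian motion. Let $X(\tau)=\int_0^\tau\hat p$ be the position of a hard wall. A test molecule leaves the left side of the wall at time $0$ with relative speed $w$. It is then reflected elastically, without acting on the wall, at times $\tau_1<\tau_2<\cdots$ and with relative speeds $w_1,w_2,\dots$. Define a positive measure $K$ and a function $\mathcal T$ by
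\begin{equation}
K=\gamma\int_0^\infty\!dw\,w^2\,\mathbb E\sum_{j\ge1}w_j\,\delta_{\tau_j},\qquad
\mathcal T(\tau)=\int_0^\tau(\tau-x)\,e^{-\gamma(\tau-x)}K(dx).\label{K}
\end{equation}
Let $\mathcal X$ be the linear span of $\tau^je^{-\gamma\tau}$ and $\tau^je^{-3\gamma\tau}$ for $0\le j\le3$.

\medskip\noindent
{\bf Theorem 2.} \emph{There are functions $P_\lambda\in\mathcal X$ such that, for every $\tau>0$,}
\begin{equation}
\av{p(0)\,p(\tau/\lambda^2)}=P_\lambda(\tau)-\lambda^4\,\mathcal T(\tau)+o(\lambda^4).\label{thm2}
\end{equation}
\emph{The function $\mathcal T$ does not depend on $U$, and for $\tau\ge2$}
\begin{equation}
\frac c\tau\le\int_\tau^\infty\mathcal T(x)\,dx\le\frac{C\ln\tau}\tau.\label{tail}
\end{equation}

Thus $\mathcal T$ has a $\tau^{-2}$ tail in the integrated sense, up to a logarithm. For the proof, take $h=\phi=p$ in (\ref{exact}).

\emph{The static terms.} The function $\hat A_4p$ is an odd cubic polynomial. For $t\ge t_c$, the time dependence of $\phi_t$ is therefore a combination of $e^{-\gamma\tau}$, $\tau e^{-\gamma\tau}$ and $e^{-3\gamma\tau}$. By linearity the same holds for $u_t$, $E_t$ and $\tilde u_t$. For $t>2t_c$ the first two terms of (\ref{exact}) thus form an element $P_\lambda$ of $\mathcal X$. We must show that $\lambda^{-4}\mathcal C\to-\mathcal T(\tau)$.

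\emph{Reduction to slow molecules.} By (\ref{product}), we may discard any part of $dY$ or $d\tilde Y$ whose contribution to $\|\mathcal V\|_2$ or $\|\tilde{\mathcal V}\|_2$ is $o(\lambda^2)$. By (\ref{Eint}), this applies to the residuals. For $t\ge t_c$,
\[
\Delta u_t=2\lambda\sigma w\,e^{-\gamma\lambda^2t}+O(\lambda^{3/2}w(Q+w)^k),
\]
and the remainder can be discarded by (\ref{sups})--(\ref{rho}).

The same leading expression may be used for $t<t_c$. Indeed, returning points have $w\le\lambda^{1-\epsilon}$ outside an event of probability smaller than every power of $\lambda$. By (\ref{flux}), their contribution over a time $t_c$ is $O(\lambda^{4-3\epsilon})$ in $L^1$. By (\ref{ret}) it is $O(\lambda^2)$ in $L^{5/2}$, and hence $o(\lambda^2)$ in $L^2$. Finally, $\check u_t=-u_t$, because $h(-p)=-p$.

Put $\hat w=w/\lambda$. Let $\chi_L(\hat w)\in[0,1]$ be continuous, equal to $1$ below $L$ and to $0$ above $2L$. A returning point with $\hat w>L$ requires $\rho_I>L$. By (\ref{product}), (\ref{ret}) and H\"older's inequality, inserting $\chi_L$ into both integrals changes $\lambda^{-4}\mathcal C$ by an amount that tends to zero as $L\to\infty$, uniformly in $\lambda$. We are left with
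\begin{equation}
-4\Bigl\langle\iint_{0<s'<s<t}e^{-\gamma\lambda^2(s'+t-s)}\,
\sigma'\hat w'\chi_L(\hat w')\;\sigma\hat w\chi_L(\hat w)\,d\tilde\mu\,d\mu\Bigr\rangle.\label{CL}
\end{equation}
By (\ref{slow}) the double integral is bounded in $L^{5/4}$. It is therefore enough to find its limit in distribution.

\emph{The limiting system.} Use the time $x=\lambda^2s$ and the molecular variables $(\lambda y,v/\lambda)$. The Appendix shows that the path of $p$ and the initial molecules converge jointly to $\hat p$ and an independent Poisson gas of uniform phase density $\nu g(0)$. The continuous parts of $\mu$ and $\tilde\mu$ converge to $-\nu g(0)\,\hat w\,d\hat w\,dx$.

Fix a path $X$, which is $C^1$, and let the limiting molecules reflect from it. The map from a collision point $(x,\hat w)$ to the incoming or outgoing straight path carries the measure $\hat w\,d\hat w\,dx$ to phase volume. Tangent paths form a null set by Sard's lemma. The map from one collision to the next thus preserves $\hat w\,d\hat w\,dx$. Time increases strictly along an orbit, and speeds stay bounded on $[0,\tau]$ by (\ref{energy}). By Poincar\'e's recurrence theorem, almost every orbit has finitely many collisions in $[0,\tau]$, in either direction of time, and all are transversal. It follows that the mean density of collisions on each face is exactly $\nu g(0)\,\hat w\,d\hat w\,dx$.

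By Skorokhod's representation we may take the convergence of paths and initial points to be almost sure. By (\ref{sups}) we may include $\lambda\sup|F|\to0$. By (\ref{energy}), only finitely many molecules contribute to (\ref{CL}). For each, transversality gives convergence of the first entry time and speed. During the collision,
\[
\frac{d^2}{ds^2}\,\frac y\lambda=-\frac{U'(y)}\lambda-\sigma\lambda F ,
\]
which tends to the equation of an oscillator of frequency $\sqrt{U''(0)}$. The molecule therefore exits after a bounded microscopic time, with $\hat w$ reversed up to $o(1)$. By induction, all its entries and exits converge to the limiting collisions. An entry precedes the exit of the same collision, so that pair does not occur in (\ref{CL}). Distinct limiting collisions almost surely have distinct times. The double integral therefore converges.

Given $X$, the limits of $\mu$ and $\tilde\mu$ are the same centered sum over a Poisson gas. In its covariance only pairs of collisions of one molecule survive, and for these $\sigma\sigma'=1$. Parametrize each pair by its earlier collision, and use the stationarity and symmetry of $\hat p$. The prefactor for the two faces is $4\cdot2\nu g(0)=\gamma$. The limit of (\ref{CL}) is then
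\[
-\gamma\int_0^\infty\!dw\,w^2\chi_L(w)\,\mathbb E\sum_{j:\,\tau_j<\tau}w_j\chi_L(w_j)\,(\tau-\tau_j)\,e^{-\gamma(\tau-\tau_j)} .
\]
Letting $L\to\infty$ proves (\ref{thm2}). The bound $|\mathcal C|\le C\lambda^4$ shows that $\mathcal T$ is finite, so $K$ is locally finite.

\emph{Lower bound on the tail.} The test molecule starts with velocity $v=\hat p(0)-w$. Restrict (\ref{K}) to $2\le\hat p(0)\le3$ and $0<v<\tau^{-1/2}$, so that $w\ge1$. Until the first recollision, the gap $\ell(x)=X(x)-vx$ obeys
\[
\ell'+\gamma\ell=w+\sqrt{2\gamma}\,\mathcal B(x)-\gamma vx,\qquad \ell(0)=0 .
\]
If the right side stays positive on $[0,\tau]$, then $\tau_1>\tau$. After Brownian scaling, this asks a Brownian motion with bounded drift, started at height at least $\tau^{-1/2}$, to stay positive for unit time. The probability is at least $c\tau^{-1/2}$.

Since $v>0$ and $X(x)/x\to0$, the stopping time $\tau_1$ is finite, and $\hat p(\tau_1)\le v\le1$. By the strong Markov property, $X(\tau_1+1)\le X(\tau_1)-1$ with conditional probability at least $c$. The molecule's velocity never increases, so it has then fallen to $-1$ or below, and $2\sum_jw_j\ge1$. Integration over $v$ gives $K((\tau,\infty))\ge c/\tau$. The lower bound follows, because $\int_\tau^\infty\mathcal T\ge\gamma^{-2}K((\tau,\infty))$.

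\emph{Upper bound on the tail.} Let $X^*$ and $p^*$ be the maxima of $|X|$ and $|\hat p|$ on $[0,4\tau]$. Returning from collision points to initial phase points $z$, we have
\[
\tau K([2\tau,3\tau])\le C\,\mathbb E\int dz\sum_{\tau_j\in[0,\tau]}w_j\sum_{\tau_l\in[2\tau,4\tau]}w_l .
\]
The path of a contributing molecule is concave, lies below $X$, and touches $X$ on both sides of $(\tau,2\tau)$. On that interval it therefore stays in $[-X^*,X^*]$, and its speed at time $3\tau/2$ is at most $4X^*/\tau$. These molecules fill a phase volume at most $CX^{*2}/\tau$. By (\ref{energy}) and the monotonicity of the velocity, each of the two sums is at most $Cp^*$.

The Gaussian bounds $\|X^*\|_4\le C\sqrt\tau$ and $\|p^*\|_4\le C\sqrt{\ln\tau}$ give $K([2\tau,3\tau])\le C\tau^{-1}\ln\tau$. Summing over geometrically growing intervals gives the same bound for $K((\tau,\infty))$. Convolution with the exponentially decaying factor in (\ref{K}) preserves it. Theorem 2 is proved.

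\medskip\noindent
{\bf Corollary.} \emph{No time-independent linear operator $\lambda^6D_6$ added to Eq.~(\ref{main}), together with any correction of order $\lambda^4$ to the initial value, reproduces the mean momentum with error $o(\lambda^4)$ for all $h$ and all $\tau>0$. In particular, the exponent in (\ref{thm1}) is sharp.}
\medskip

To see this, take $f_0=pg$, which is half the difference of the probability densities $\frac12(1\pm p)^2g$. Expand the solution as $f^{(0)}+\lambda^2f^{(1)}+\lambda^4f^{(2)}$. Then $f^{(0)}=e^{-\gamma\tau}pg$, and $f^{(1)}$ is a combination of $e^{-\gamma\tau}$, $\tau e^{-\gamma\tau}$ and $e^{-3\gamma\tau}$. The moment $m_2=\int pf^{(2)}dp$ obeys
\[
m_2'+\gamma m_2=\int p\,(D_4+\kappa D_2)f^{(1)}dp+e^{-\gamma\tau}\int p\,D_6(pg)\,dp .
\]
The predicted correlation function thus lies in $\mathcal X$. If it were correct to $o(\lambda^4)$, Eq.~(\ref{thm2}) would make $\mathcal T$ a pointwise limit of elements of $\mathcal X$. This space is finite-dimensional, so $\mathcal T$ would belong to it and decay exponentially. That contradicts (\ref{tail}).

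\section{Concluding remarks}

A finite collision time changes van Kampen's equation only through the number $\kappa$ of Eq.~(\ref{kappa}). For the parabolic potential $\kappa=\sqrt{2\pi}\,\nu/\omega$, and the additional operator is
\[
\kappa D_2=\frac{8\nu^2}{\omega}\{\partial p+\partial^2\}.
\]
Its drift coefficient agrees with Ref.~\cite{P08}, while its diffusion coefficient is half as large. The difference is the commutator in (\ref{undress}), which converts the dressed momentum into the true one. Theorem 1(b) with $h=1$ gives $\av{\Pi^2}=1+\lambda^2\kappa+O(\lambda^4)$. The excess temperature found in Ref.~\cite{P08} is thus the equilibrium variance of $\Pi$, and it does not conflict with Gibbs statistics. By Theorem 1(a), every limit point of the mean of $p^2$ as $t\to\infty$ is $1+O(\lambda^4)$.

The results are restricted to a one-dimensional ideal gas, to the stated class of potentials, and to smooth initial distributions. The density is fixed as $\lambda\to0$. We have not proved convergence to equilibrium at fixed $\lambda$. Likewise, the tail (\ref{tail}) describes the coefficient of $\lambda^4$, with $\lambda\to0$ taken before $\tau\to\infty$.

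\renewcommand{\theequation}{A\arabic{equation}}
\setcounter{equation}{0}
\section*{Appendix}

Here we prove the bounds (\ref{sups}) and (\ref{slow}), and the convergence used in Section VI. An event is called negligible if its probability is smaller than every power of $\lambda$.

\emph{Size of the local state.} Every molecule satisfies $|\dot y|\le r$ and $|\dot r|\le\lambda^2|F|$. Put $\xi=\int_0^1|F|\,ds$, which has bounded moments by stationarity. A molecule that visits the zone during $[0,1]$ initially has $y\ge-r-\xi$. Hence
\[
\sup_{[0,1]}Q\le C(1+\xi)^3\Bigl\{1+|p|+\sum_{\rm all\ molecules}\frac{(1+r_i)^3}{1+y_i^2}\Bigr\}_{s=0},
\]
and the right side has bounded moments. Covering $I$ by unit intervals gives $\|\sup_IQ\|_{q}\le C_{q}\lambda^{-2/q}$ for every $q$. Taking $q$ large proves the first bound in (\ref{sups}). In particular, the event $\sup_IQ\ge\lambda^{-\epsilon}$ is negligible for every $\epsilon>0$.

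\emph{Two mechanical inequalities.} Integrate (\ref{psidot}) over all visits of one molecule to the zone during a time interval. This gives
\begin{equation}
2\sum_{\rm entries}w\le(\Psi\one[y>0])_{\rm end}+\int\bigl\{U'+2\lambda^2|F|\,\one[y>0]\bigr\}\,ds.\label{impulse}
\end{equation}
Summed over molecules, it shows that $\int w\,|d\mu|$ over a bounded interval has all moments. With the bound on $\sup Q$, this is the integrability claimed in Section II.

Next let $\bar r=\sqrt{v^2+2U}$. Equations (\ref{eom}) give $d(\bar r^2/2)=\sigma\lambda p\,dv$, and $v$ never increases. For any two times in $I$,
\[
|\bar r_2^2-\bar r_1^2|\le2\lambda\sup_I|p|\;|v_2-v_1|\le2\lambda\sup_I|p|\,(\bar r_1+\bar r_2).
\]
Therefore, however many collisions occur,
\begin{equation}
|\bar r_2-\bar r_1|\le2\lambda\sup_I|p|.\label{energy}
\end{equation}
The same argument applies on any time interval. It also applies to elastic reflections from a moving hard wall, with $\bar r=|v|$ and with the wall velocity in place of $\lambda p$.

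\emph{Impulse of slow molecules.} Let $\rho\ge1+\sup_I|p|$. Suppose that a molecule enters with $w\le\lambda\rho$ at some time in $I$. By (\ref{energy}) it has $\bar r\le4\lambda\rho$ throughout $I$, and so $|y|\le5\rho/\lambda$ at time $s_0$. The number of such molecules is at most $C\rho^4\mathcal N$, where
\[
\mathcal N=\sum_{\rm all\ molecules}\frac1{(1+\lambda^2y_i^2)(1+v_i^2/\lambda^2)}\,\bigg|_{s_0}.
\]
The summand is at most one and has a bounded integral, so $\mathcal N$ has bounded moments.

For each of these molecules, $\Psi\le10\lambda\rho$ and $\int_IU'\,ds=|v_{\rm end}-v_{\rm start}|\le8\lambda\rho$. In (\ref{impulse}) use the inequality
\[
\lambda^2|F|\,\one[y>0]\le U'+\lambda^2|F|\,\one[0<U'<\lambda^2|F|].
\]
The continuous part of $|d\mu|$ contributes at most $C\lambda\rho^3$ to $\Sigma_I(\rho)$. Altogether,
\begin{equation}
\Sigma_I(\rho)\le C\lambda\rho^5(1+\mathcal N)+\lambda^2\int_I|F|\,n^\flat\,ds,\label{Sigma}
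\end{equation}
where $n^\flat\le Q$ counts the molecules with $0<U'(y)<\lambda^2|F|$ and $|v|\le4\lambda\rho$. By stationarity, the last term has bounded moments of all orders.

\emph{The particle's path.} Fix $\epsilon=1/10$. Equations (\ref{chain}) and (\ref{Gpsi}) give
\[
d\Pi=\{-\lambda^2\gamma p+O(\lambda^3Q^k)\}\,ds+\int_{\sigma,w}2\lambda\sigma w\,d\mu .
\]
Split the last integral at $v=\lambda^{1-\epsilon}$, and stop it when $|p|$ first reaches $\lambda^{-\epsilon}$. Stopping within $I$ is a negligible event. Outside a negligible event, the part with $v\le\lambda^{1-\epsilon}$ is at most $2\lambda\Sigma_I(2\lambda^{-\epsilon})$. By (\ref{Sigma}) this is $O(\lambda)$ in every $L^q$.

In the other part, denoted by $\mathcal M_s$, each molecule is faster than the particle has been since $s_0$. Hence $s_-<s_0$. Inserting such a molecule changes neither the local history on $[s_0,s]$ nor the molecules that had $|v|\le\lambda^{1-\epsilon}$ at time $s_0$. By (\ref{flux}), $\mathcal M$ is a martingale for the filtration generated by these data, and the continuous part of (\ref{mu}) is its compensator. Thus
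\begin{equation}
p_s=p_{s_0}-\lambda^2\gamma\int_{s_0}^sp\,ds'+\mathcal M_s+o(1),\label{OU}
\end{equation}
where the supremum over $I$ of the remainder tends to zero in every $L^q$.

The predictable quadratic variation of $\mathcal M$ grows at the rate $\lambda^2(2\gamma+o(1))$ until stopping. The expected sum over $I$ of the $q$th absolute powers of its jumps is $O(\lambda^{q-2})$. For $q\ge2$, the Burkholder-Rosenthal inequality bounds $\av{\sup_I|\mathcal M|^q}$ by a constant times this sum plus the $(q/2)$th moment of that variation. The drift in (\ref{OU}) has bounded moments by stationarity. This proves the second bound in (\ref{sups}).

The same estimates hold on intervals of length $\tau\lambda^{-2}$ for any fixed $\tau$. A martingale whose largest jump tends to zero in $L^2$, and whose continuous predictable variation tends to $2\gamma x$, converges to $\sqrt{2\gamma}\,\mathcal B(x)$~\cite{EK}. The limit is independent of the data contained in the initial filtration. By (\ref{OU}), the path of $p$ converges to $\hat p$, independently of the initial slow molecules. In the variables $(\lambda y,v/\lambda)$, the intensity of these molecules tends to $\nu g(0)$ outside the particle and to zero inside. This is the convergence used in Section VI.

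\emph{Proof of (\ref{slow}).} By (\ref{sups}) we may enlarge $\rho$ so that $\rho\ge1+\sup_I|p|$, keeping its moments bounded. The first term of (\ref{Sigma}) is then $O(\lambda)$ in every $L^q$.

For any $\epsilon>0$, outside a negligible event, both $\rho$ and $\sup_I|F|$ are at most $C\lambda^{-\epsilon}$. Since $U'\ge k_-y$, the number $n^\flat$ at each time is then bounded by a Poisson variable of mean $C\lambda^{3-2\epsilon}$. The last term of (\ref{Sigma}) has $L^q$ norm $O(\lambda^{-\epsilon+(3-2\epsilon)/q})$. For $q<3$ and small $\epsilon$ this is $o(\lambda)$, which proves (\ref{slow}).

\end{document}
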